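\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{eg}[thm]{\bf Example}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{mydef}[thm]{\bf Definition}
\newtheorem{lem}[thm]{\bf Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Mah}{\mathsf{M}}
\newcommand{\Ar}{\mathrm{Ar}}
\newcommand{\hdeg}{\widehat{\deg}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nm}{Nm}

\title{Ostrowski's theorem and heights of plane curves}
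\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that if $f\in\ZZ[x,y]$ is absolutely irreducible of degree $d$ and height $H$, then the primes modulo which $f$ is not absolutely irreducible have product at most $(dH)^{cd}$, for an absolute constant $c$. This replaces the quadratic exponent in Ruppert's bound $(d^3H)^{d^2-1}$ by a linear one, uniformly in $d$ and $H$. For $H\geq d$ the bound is optimal up to the value of $c$. In the course of the proof, we show that if the curve $f=0$ has genus $g\geq 2$, then its Faltings height and the self-intersection of its dualizing sheaf are at most $cg\log(dH)$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Reduction modulo a prime is one of the basic ways to study a polynomial with integer coefficients: it underlies factorization algorithms, effective forms of Hilbert's irreducibility theorem, and the determinant method for counting rational points. In these applications one needs the reduction of an irreducible curve to stay irreducible. Ostrowski \cite{ostrowski} and Noether \cite{noether} proved that this fails for only finitely many primes. To obtain uniform results, such as those of \cite{ccdn}, one has to bound these primes in terms of both the degree and the coefficients.

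Let $f\in\ZZ[x,y]$ be absolutely irreducible of total degree $d\geq2$, and let $H$ be its height, the largest absolute value of a coefficient. We call a prime $p$ \emph{bad} if the reduction of $f$ is not irreducible in $\Fbar[x,y]$. Bounds for bad primes have been given by Schmidt \cite{schmidt}, Ruppert \cite{ruppert86,ruppert99}, Kaltofen \cite{kaltofen}, Zannier \cite{zannier} and Gao--Rodrigues \cite{gao}. In terms of $d$ and $H$, the best of these is Ruppert's bound from 1986,
\[p\leq (d^3H)^{d^2-1}.\]
It comes from a determinant of size $d^2-1$ that vanishes on reducible curves. The refinements in \cite{ruppert99,gao} take the bidegree or the Newton polygon into account, and are still quadratic for a general polynomial. Known examples only force a linear exponent, and in \cite{ruppert99} Ruppert expresses the belief that his exponent is not the true one. The same number $d^2-1$ appears in the geometric version of the problem, which concerns reducible members of a pencil \cite{lorenzini,vistoli,buse}.

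In this paper, we approach the problem through intersection theory on a regular model of the curve. Our main results are:
\begin{itemize}
\item We bound the product of all bad primes, with an exponent that is linear in $d$ and with no further dependence on $d$.
\item We bound the Arakelov invariants of the curve $f=0$ by a constant multiple of $g\log(dH)$, where $g$ is its geometric genus.
\end{itemize}
These are Theorems \ref{thm:intro1} and \ref{thm:intro2}. Throughout, $X\ll Y$ means that $X\leq cY$ for an effectively computable absolute constant $c$. No implied constant depends on the degree or the genus.

\begin{thm}\label{thm:intro1} Let $f\in\ZZ[x,y]$ be absolutely irreducible of degree $d\geq 2$ and height $H$. Then
\[\sum_{p\ \mathrm{bad}}\log p\ll d\log(dH).\]
\end{thm}

For instance, a polynomial with coefficients in $\{0,\pm1\}$ has no bad prime larger than $d^{cd}$. For all $d,H\geq2$ there is a polynomial with a bad prime larger than $H^d$ (Example \ref{eg:sharp}), so the theorem gives the right order of magnitude whenever $H\geq d$. We have not computed the constant.

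At a bad prime $p$, the fibre of a regular model of the curve has a component $A$ that carries at most half of the degree. The number $\delta=-A^2$ measures how tightly $A$ is attached to the rest of the fibre. This leads to two questions:
\begin{enumerate}
\item For how many primes can $\delta$ be large?
\item For how many primes can $\delta$ be small?
\end{enumerate}
The dividing line is $\delta\approx g/d$. The first question is answered by the Noether formula, once the Faltings height is under control. Let $C$ be a curve over $\QQ$ of genus $g\geq2$, with minimal regular model $S_0$ over $\ZZ$. We write $h(C)$ for the Faltings height of $S_0$, $\bar\omega_0$ for its Arakelov dualizing sheaf, and $e_p$ for the Euler characteristic of its geometric fibre at $p$ minus $2-2g$; see \S\ref{sec:background}.

\begin{thm}\label{thm:intro2} Let $f$ be as in Theorem \ref{thm:intro1}, and suppose that the smooth projective model $C$ of the curve $f=0$ has genus $g\geq2$. Then
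\[h(C)\ll g\log(dH),\qquad \bar\omega_0^2\ll g\log(dH),\qquad \sum_p e_p\log p\ll g\log(dH).\]
\end{thm}

It matters here that $g$ is the geometric genus, which for a singular curve can be much smaller than $d^2$. Arakelov invariants have been bounded by means of a map to $\PP^1$ before, for modular curves in \cite{ec} and in terms of the Belyi degree by Javanpeykar \cite{javanpeykar}. We follow the same general plan, but measure heights at the points lying over roots of unity.

The second question is answered by the Hodge index theorem. A loosely attached component lowers the self-intersection of every divisor of degree zero that has non-zero degree on it. We use three kinds of divisor, and the adjunction formula shows that one of them always detects $A$.

\paragraph{\textbf{Plan of the paper}} In \S\ref{sec:background}, we collect the results that we need from Arakelov theory. In \S\ref{sec:covers}, we estimate the dualizing sheaf of a cover of $\PP^1$, and in \S\ref{sec:invariants} we deduce Theorem \ref{thm:intro2}. Loosely attached components are treated in \S\ref{sec:components}. We prove Theorem \ref{thm:intro1} in \S\ref{sec:plane}. The examples in \S\ref{sec:example} show that the bounds are sharp.

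\section{Background}\label{sec:background}
Let $K$ be a number field. By an \emph{arithmetic surface} we mean a regular flat projective curve $S$ over $\cO_K$ whose generic fibre is geometrically connected. We write $\omega_S$ for its relative dualizing sheaf. For models and desingularization, see \cite{liu}.

\subsection{Intersection numbers}
All metrics are smooth and invariant under complex conjugation, and $S(\CC)$ is taken over all embeddings of $K$. Let $\bar N$ be a Hermitian line bundle and $T$ a prime divisor. If $s$ is a rational section of $N$ whose divisor does not contain $T$, then
\[\hdeg(\bar N|T)=(\Div s\cdot T)_{\mathrm{fin}}-\sum_{P\in T(\CC)}\log\|s(P)\|,\]
where each closed point in the first term is weighted by the logarithm of the size of its residue field. We extend this linearly in $T$. If $s'$ is a non-zero rational section of a second Hermitian line bundle $\bar N'$, the intersection number is
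\begin{equation}\label{eq:pairing}
\bar N\cdot\bar N'=\hdeg(\bar N|\Div s')-\int_{S(\CC)}\log\|s'\|\,c_1(\bar N).
\end{equation}
It is symmetric and bilinear, and satisfies the projection formula. A vertical divisor $V$ is regarded as the line bundle $\cO(V)$ with $\|1\|=1$. The Hodge index theorem of Faltings \cite{faltings} and Hriljac \cite{hriljac} (see \cite{moriwaki} for arbitrary metrics) states that $\bar D^2\leq0$ if $D$ has degree zero on the generic fibre. By scaling, this also holds for rational combinations of Hermitian line bundles.

A \emph{geometric component} at a finite place $v$ is an irreducible component $A$ of the fibre over an algebraic closure of the residue field. We set $\delta(A)=-A^2$, computed over the maximal unramified extension of $\cO_{K,v}$. This is a positive integer if the geometric fibre has more than one component.

\begin{lem}\label{lem:hodge} Suppose that $\bar D$ has degree zero on the generic fibre. For each $v$ in a finite set of finite places, let $A_v$ be a geometric component at $v$ with $\delta(A_v)>0$. Then
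\[\sum_v\frac{(\deg D|_{A_v})^2}{\delta(A_v)}\log Nv\leq-\bar D^2.\]
\end{lem}
\begin{proof}
Let $V_v$ be the sum of the $s_v$ distinct Galois conjugates of $A_v$, which is a divisor on $S$. Distinct components meet non-negatively, so
\[\bar D\cdot V_v=s_v\deg D|_{A_v}\log Nv,\qquad V_v^2\geq-s_v\delta(A_v)\log Nv.\]
Apply the Hodge index theorem to $\bar D+\sum_v c_vV_v$ with $c_v=\deg D|_{A_v}/\delta(A_v)$, and use $s_v\geq1$.
\end{proof}

We also need a standard fact about base change.

\begin{lem}\label{lem:basechange} Let $S$ be an arithmetic surface over $\ZZ$, and let $S_K$ be the minimal desingularization of the normalization of $S\otimes\cO_K$. Then the pullback of $\omega_S$ to $S_K$ is $\omega_{S_K}(V)$ for an effective vertical divisor $V$.
\end{lem}
\begin{proof}
The two sheaves agree on the generic fibre, which defines $V$. The dualizing sheaf of $S\otimes\cO_K$ is the pullback of $\omega_S$. Hence along a curve that is not exceptional for the desingularization, $V$ is the conductor of the normalization, and has non-negative multiplicity. Write $V=V_+-V_-$ with $V_\pm$ effective and without common components. Then $V_-$ is exceptional, and by minimality
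\[0\geq-\omega_{S_K}\cdot V_-=V\cdot V_-\geq-V_-^2.\]
The intersection form on exceptional curves is negative definite, so $V_-=0$.
\end{proof}

\subsection{Green functions}
Let $\mu$ be a smooth probability measure on a compact connected Riemann surface of genus $g\geq2$. Its Green function $G_\mu(P,Q)$ is the symmetric function determined by
\[\tfrac{i}{\pi}\partial\bar\partial\, G_\mu(P,\cdot)=\mu-[P],\qquad\int G_\mu(P,Q)\,d\mu(Q)=0,\]
where $[P]$ is the unit mass at $P$. If $\sigma$ is a probability measure with continuous potential, then
\begin{equation}\label{eq:energy}
\iint G_\mu\,d\sigma\,d\sigma\geq0,
\end{equation}
because the left hand side is a positive multiple of the Dirichlet integral of that potential. We metrize $\cO(P)$ and $\omega$ by
\[-\log\|1\|=G_\mu(P,\cdot),\qquad \log\|dw\|_\mu(P)=\lim_{Q\to P}\big(G_\mu(P,Q)+\log|w(P)-w(Q)|\big),\]
where $w$ is a local coordinate. Then $\cO(P)$ has curvature $\mu$, and the residue map $\omega(P)|_P\to\CC$ is an isometry.

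The Arakelov metric is the case of the canonical measure $\mu_\Ar$; it has curvature $(2g-2)\mu_\Ar$. To compare the two metrics, set
\[u(P)=\int G_{\mu_\Ar}(P,Q)\,d\mu(Q),\qquad I=\int u\,d\mu.\]
By \eqref{eq:energy}, $I\geq0$. The defining properties give $G_\mu(P,Q)=G_{\mu_\Ar}(P,Q)-u(P)-u(Q)+I$, and hence
\begin{equation}\label{eq:compare}
-\log\|\cdot\|_\mu=-\log\|\cdot\|_\Ar+2u-I,\qquad c_1(\omega,\|\cdot\|_\mu)=2g\mu_\Ar-2\mu.
\end{equation}

\subsection{The Noether formula}
Let $C$ be a smooth projective geometrically connected curve over $\QQ$ of genus $g\geq2$, with minimal regular model $S_0$. Let $\bar\omega_0$ be $\omega_{S_0}$ with the Arakelov metric. We define $h(C)$ as minus the logarithm of the covolume of the lattice $H^0(S_0,\omega_{S_0})$, for the norm $\|\alpha\|^2=\frac i2\int\alpha\wedge\bar\alpha$. We set $e_p=\chi(S_0\otimes\Fbar)-(2-2g)$, where $\chi$ is the $\ell$-adic Euler characteristic. We use three results from the literature.
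\begin{enumerate}
\item The Noether formula states that
\[12\,\hdeg\det R\Gamma(S_0,\omega_{S_0})=\bar\omega_0^2+\sum_p(e_p+\mathrm{sw}_p)\log p+\delta_{\mathrm{Fal}}(C)-4g\log2\pi.\]
Here $\mathrm{sw}_p\geq0$ is the Swan conductor and $\delta_{\mathrm{Fal}}$ is Faltings' delta invariant. It is due to Faltings \cite{faltings} and Moret-Bailly \cite{mb} for semi-stable models, and the local terms for regular models are due to Saito \cite{saito}.
\item Wilms \cite{wilms} proved that $\delta_{\mathrm{Fal}}(C)>-2g\log(2\pi^4)$.
\item Faltings \cite{faltings} proved that the Arakelov dualizing sheaf of a semi-stable minimal arithmetic surface of genus at least $2$ has non-negative self-intersection.
\end{enumerate}

\begin{cor}\label{cor:noether} We have $\bar\omega_0^2\geq0$, and $\sum_pe_p\log p-12h(C)\ll g$.
\end{cor}
\begin{proof}
Let $K$ be a field over which $C$ has semi-stable reduction, and let $\bar\omega_1$ be the Arakelov dualizing sheaf of the minimal model over $\cO_K$. Pull both sheaves back to $(S_0)_K$. By Lemma \ref{lem:basechange} and the formula for the dualizing sheaf of a blow-up, $\bar\omega_0=\bar\omega_1+V$ with $V$ effective and vertical. Both sheaves have non-negative degree on vertical curves, so
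\[[K:\QQ]\,\bar\omega_0^2=\bar\omega_1^2+V\cdot(\bar\omega_0+\bar\omega_1)\geq0.\]
The left hand side of the Noether formula is $12h(C)-12\log\#H^1(S_0,\omega_{S_0})_{\mathrm{tors}}$. The second claim now follows from the bound of Wilms.
\end{proof}

\begin{lem}\label{lem:euler} For every prime $p$ and every geometric component $A$ of $S_0$ at $p$, we have $0\leq\delta(A)\leq2e_p$.
\end{lem}
\begin{proof}
Let $F$ be the geometric fibre and $R=\sum A_i$ its reduction. For a point $s\in R$, let $r_s$ be the number of branches and $\ell_s$ the colength of $\cO_{R,s}$ in its normalization. Then
\[\chi(R)=2\chi(\cO_R)+\sum_s(2\ell_s-r_s+1).\]
We have $\ell_s\geq r_s-1$ and $\sum_s\ell_s\geq\sum_{i<j}A_i\cdot A_j$. By adjunction, and because $\omega_{S_0}$ has non-negative degree on each $A_i$,
\[e_p\geq\omega_{S_0}\cdot(F-R)-R^2+\sum_{i<j}A_i\cdot A_j\geq-R^2+\sum_{i<j}A_i\cdot A_j.\]
On the other hand, $\sum_i\delta(A_i)=-R^2+2\sum_{i<j}A_i\cdot A_j$. The lemma follows, since $-R^2$ and all the $\delta(A_i)$ are non-negative.
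\end{proof}

\section{Covers of the line}\label{sec:covers}
In this section, $C$ is a smooth projective geometrically connected curve over $\QQ$ of genus $g\geq2$, and $x:C\to\PP^1$ is a map of degree $k$. Let $B$ be the integral closure of $\ZZ[x]$ in $\QQ(C)$. It is finite and flat over $\ZZ[x]$, and we let $\Delta\in\ZZ[x]$ be its discriminant. For a non-zero polynomial, $\Mah$ denotes the mean of $\log|\cdot|$ over the unit circle. This is additive in products and non-negative on $\ZZ[x]$.

\begin{mydef} The \emph{size} of the cover $(C,x)$ is
\[\lambda=\frac1k\Mah(\Delta)+\log(2+\deg\Delta).\]
A \emph{model} of the cover is an arithmetic surface $S$ over $\ZZ$ with generic fibre $C$, such that $x$ extends to a morphism $S\to\PP^1_\ZZ$.
\end{mydef}

Note that $\lambda\geq\log2$. We fix a model $S$. The morphism $x$ contracts finitely many vertical curves. Over the complement of their images in $\mathbb{A}^1_\ZZ$, the surface $S$ coincides with $\Spec B$.

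\subsection{Roots of unity}
Choose a smooth rotation-invariant probability measure $\nu$ on $\CC$, supported in the annulus $e^{-1/g}\leq|w|\leq1$. Its potential is
\[\varphi(x)=\int\log|x-w|\,d\nu(w)=\int\log\max(|x|,|w|)\,d\nu(w).\]
Thus
\begin{equation}\label{eq:phi}
-1/g\leq\varphi(x)-\log^+|x|\leq0,\qquad\varphi(x)=\log|x|\ \text{ for }|x|\geq1.
\end{equation}
We metrize $\cO(\infty)$ on $\PP^1_\ZZ$ by $-\log\|1\|=\varphi$. The curvature is $\nu$, the point $\infty$ and all roots of unity have height zero, and the self-intersection is $\int\varphi\,d\nu\geq-1/g$. Let $\bar L$ be the pullback of this Hermitian line bundle to $S$, and set $\mu=x^*\nu/k$. Then
\begin{equation}\label{eq:L}
c_1(\bar L)=k\mu,\qquad\bar L^2\geq-k/g.
\end{equation}

For a prime $q$, let $\Phi_q=(x^q-1)/(x-1)$, and let $T_q$ be the divisor of zeros of $\Phi_q$ on $S$. A given closed point of $\PP^1_\ZZ$ lies on $\Phi_q=0$ for only finitely many $q$. So for large $q$, the divisor $T_q$ is horizontal and reduced, and avoids the contracted curves. All limits below are taken over primes $q\to\infty$.

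\begin{lem}\label{lem:limit} For every Hermitian line bundle $\bar N$ on $S$,
\[\bar N\cdot\bar L=\lim_q\frac{\hdeg(\bar N|T_q)}{q-1}+\int_{C(\CC)}\big(\varphi(x)-\log^+|x|\big)\,c_1(\bar N).\]
\end{lem}
\begin{proof}
We apply \eqref{eq:pairing} to the section $\Phi_q$ of $L^{\otimes(q-1)}$. If $\psi(w)=\log|w-1|-\log^+|w|$, then
\[-\log\|\Phi_q\|=(q-1)\big(\varphi(x)-\log^+|x|\big)-\psi(x^q)+\psi(x).\]
It suffices to show that $\int\psi(x^q)\,c_1(\bar N)$ is bounded as $q$ varies. For each $s<\infty$, the mean of $|\psi|^s$ over a circle centred at $0$ is bounded independently of the radius. So the functions $\psi(x^q)$ are bounded in $L^s(\PP^1(\CC))$. The push-forward of the smooth form $c_1(\bar N)$ has a density in $L^{s'}$ for some $s'>1$, and H\"older's inequality applies.
\end{proof}

\subsection{The dualizing sheaf}
Let $\bar\omega_\mu$ be $\omega_S$ with the metric $\|\cdot\|_\mu$. For $\xi$ on the unit circle, let $r(\xi)$ be the minimum of $1/2$ and the distance from $\xi$ to the roots of $\Delta$. The next lemma uses the familiar device of spreading a point mass over a small circle, as in \cite{frl}.

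\begin{lem}\label{lem:robin} If $x(P)=\xi$ lies on the unit circle and $r(\xi)>0$, then
\[\log\|dx\|_\mu(P)\geq\log r(\xi)-1.\]
\end{lem}
\begin{proof}
The function $w=x-\xi$ maps a neighbourhood of $P$ isomorphically onto the disc of radius $r(\xi)$. On this neighbourhood, write
\[G_\mu(w,w')=-\log|w-w'|+R(w,w').\]
Then $R$ is smooth, $\frac i\pi\partial\bar\partial R=\mu$ in each variable, and $R(0,0)=\log\|dx\|_\mu(P)$. Let $\sigma$ be the uniform probability measure on the circle $|w|=s$, where $s<r(\xi)$. Jensen's formula in each variable gives
\[\iint G_\mu\,d\sigma\,d\sigma=-\log s+R(0,0)+2\int_0^s\mu(|w|<\tau)\,\frac{d\tau}{\tau}.\]
A disc of radius $\tau\leq1/2$ centred at $\xi$ lies in a sector of angle $2\arcsin\tau$. Since $\nu$ is rotation-invariant, $\mu(|w|<\tau)\leq\tau$. So the last term is at most $1$. Now use \eqref{eq:energy} and let $s\to r(\xi)$.
\end{proof}

\begin{prop}\label{prop:W} We have
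\[\lim_q\frac{\hdeg(\bar\omega_\mu|T_q)}{q-1}\ll k\lambda.\]
\end{prop}
\begin{proof}
We compute with the rational section $dx$. Near $T_q$ we have $S=\Spec B$ and $\omega_S=B^\vee dx$, where $B^\vee$ is the inverse different. So $\Div(dx)$ is the different, whose norm is $\Delta$. By the projection formula,
\[(\Div(dx)\cdot T_q)_{\mathrm{fin}}=\log\#\big(\ZZ[x]/(\Phi_q,\Delta)\big)=\sum_{\Phi_q(\zeta)=0}\log|\Delta(\zeta)|.\]
Therefore $\hdeg(\bar\omega_\mu|T_q)=\sum_\zeta\Psi(\zeta)$, where
\[\Psi(\xi)=\log|\Delta(\xi)|-\sum_{x(P)=\xi}\log\|dx\|_\mu(P).\]
Near a branch point $\xi_0$, a point of ramification index $e$ contributes $(e-1)\log|\xi-\xi_0|$ plus a continuous function to the sum, and it contributes $e-1$ to the order of $\Delta$. Hence $\Psi$ extends continuously to $\CC$, and the limit is the mean of $\Psi$ over the unit circle. By Lemma \ref{lem:robin}, this is at most
\[\Mah(\Delta)+k+k\int_0^1\log\frac1{r(e^{2\pi i\theta})}\,d\theta.\]
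For $\tau\leq1/2$, the set of $\theta$ with $r(e^{2\pi i\theta})<\tau$ has measure at most $\tau\deg\Delta$. So the integral is $\ll\log(2+\deg\Delta)$.
\end{proof}

We denote the pullback of $\bar\omega_0$ along $S\to S_0$ by the same symbol.

\begin{cor}\label{cor:omegaL} We have $\bar\omega_0\cdot\bar L\ll k\lambda$.
\end{cor}
\begin{proof}
Let $\bar\omega_\Ar$ be $\omega_S$ with the Arakelov metric. It is the sum of $\bar\omega_0$ and an effective vertical divisor, so $\bar\omega_0\cdot\bar L\leq\bar\omega_\Ar\cdot\bar L$. By \eqref{eq:compare} and \eqref{eq:L},
\[\bar\omega_\mu\cdot\bar L=\bar\omega_\Ar\cdot\bar L+k\int(2u-I)\,d\mu=\bar\omega_\Ar\cdot\bar L+kI\geq\bar\omega_\Ar\cdot\bar L.\]
Finally, apply Lemma \ref{lem:limit} to $\bar\omega_\mu$. The limit is bounded by Proposition \ref{prop:W}. The integral is at most $(2g+2)/g\leq3$, by \eqref{eq:compare} and \eqref{eq:phi}.
\end{proof}

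\begin{rem} The energy $I$ can be very large when $C$ is close to a singular curve. We never have to estimate it, because it enters with a favourable sign.
\end{rem}

\section{Arakelov invariants}\label{sec:invariants}
We keep the notation of \S\ref{sec:covers}. To bound the Faltings height, we show that the lattice of integral differentials has no very short vectors.

\begin{lem}\label{lem:short} Every non-zero $\alpha\in H^0(S_0,\omega_{S_0})$ satisfies $-\log\|\alpha\|\ll\lambda$.
\end{lem}
\begin{proof}
The form $\alpha$ is also a section of $\omega_S$, so $\alpha=\phi\,dx$ with $\phi\in B^\vee$. Hence $\Delta\cdot\Nm(\phi)$ is a non-zero element of $\ZZ[x]$, where $\Nm$ is the norm to $\QQ(x)$. Consider a circle $|x|=\rho$ with
\[1\leq\rho\leq1+\frac1{2+\deg\Delta}.\]
On it, the mean of $\log|\Delta\Nm(\phi)|$ is at least $\Mah(\Delta\Nm(\phi))\geq0$, while the mean of $\log|\Delta|$ is at most $\Mah(\Delta)+\deg\Delta\cdot\log\rho\leq\Mah(\Delta)+1$. By the inequality of arithmetic and geometric means, the mean of $\sum_{x(P)=\xi}|\phi(P)|^2$ over this circle is at least
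\[k\exp\big(-2(\Mah(\Delta)+1)/k\big).\]
Integrating over $\rho$, we obtain
\[\|\alpha\|^2\geq\frac{2\pi}{2+\deg\Delta}\exp\big(-2\Mah(\Delta)/k-2\big).\qedhere\]
\end{proof}

\begin{thm}\label{thm:invariants} For a cover $(C,x)$ of size $\lambda$ and genus $g\geq2$,
\[h(C)\ll g\lambda,\qquad\bar\omega_0^2\ll g\lambda,\qquad\sum_pe_p\log p\ll g\lambda.\]
\end{thm}
\begin{proof}
By Minkowski's theorem, $H^0(S_0,\omega_{S_0})$ has a non-zero vector of length at most $\sqrt g\,e^{-h(C)/g}$. The Riemann--Hurwitz formula gives $g\leq\deg\Delta$, so $\log g\leq\lambda$. The first bound follows from Lemma \ref{lem:short}, and the third then follows from Corollary \ref{cor:noether}. For the second, let $\bar D=\bar\omega_0/(2g-2)-\bar L/k$. By Corollary \ref{cor:omegaL} and \eqref{eq:L},
\begin{equation}\label{eq:D}
\frac{\bar\omega_0^2}{(2g-2)^2}-\bar D^2=\frac{\bar\omega_0\cdot\bar L}{(g-1)k}-\frac{\bar L^2}{k^2}\ll\frac\lambda g.
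\end{equation}
Since $D$ has degree zero on $C$, we have $-\bar D^2\geq0$.
\end{proof}

We now return to an absolutely irreducible $f$ of degree $d\geq2$ and height $H$. Its degrees $m$ in $x$ and $n$ in $y$ are both positive. Write
\[f=f_0(x)+f_1(x)y+\cdots+f_n(x)y^n,\]
and let $\Delta_f\in\ZZ[x]$ be its discriminant with respect to $y$. This divides the resultant of $f$ and $\partial f/\partial y$, a determinant of size $2n-1$ whose entries are at most $d(d+1)H$ on the unit circle. Therefore
\begin{equation}\label{eq:disc}
\Mah(\Delta_f)\ll n\log(dH),\qquad\deg\Delta_f\leq2d^2.
\end{equation}
Recall from \cite{bm} that the $n$ elements
\begin{equation}\label{eq:order}
1,\quad f_ny,\quad f_ny^2+f_{n-1}y,\quad\dots,\quad f_ny^{n-1}+\cdots+f_2y
\end{equation}
are integral over $\ZZ[x]$ and have discriminant $\Delta_f$.

\begin{proof}[Proof of Theorem \ref{thm:intro2}]
The coordinate $x$ has degree $n$ on $C$. By \eqref{eq:order}, the discriminant of this cover divides $\Delta_f$. So $\lambda\ll\log(dH)$ by \eqref{eq:disc}, and Theorem \ref{thm:invariants} applies.
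\end{proof}

\section{Components of a fibre}\label{sec:components}
Theorem \ref{thm:invariants} and Lemma \ref{lem:euler} bound a sum of the numbers $\delta(A)$. We now bound a weighted sum of their reciprocals. The divisors that we use are not defined over $\QQ$: they compare a single point over a root of unity with a whole fibre of $x$.

\begin{prop}\label{prop:components} Let $S$ be a model of a cover $(C,x)$ of degree $k$, size $\lambda$ and genus $g\geq2$. Let $\cB$ be a finite set of primes, none of which divides $\Delta$ in $\ZZ[x]$. For each $p\in\cB$, let $A_p$ be a geometric component at $p$ on which $x$ has degree $a_p$, where $1\leq a_p\leq k/2$. Then
\[\sum_{p\in\cB}\frac{a_p}{\delta(A_p)}\log p\ll k\lambda.\]
\end{prop}
\begin{proof}
For $p\in\cB$, the map $x$ is \'etale over the generic point of $\PP^1_{\mathbb{F}_p}$. As $a_p<k$, the geometric fibre has a component other than $A_p$, and so $\delta(A_p)>0$. Take $q\notin\cB$ so large that $T_q$ avoids the contracted curves and $\Phi_q$ is coprime to $\Delta$ modulo each $p\in\cB$. Then $T_q$ is \'etale over these primes and lies in the smooth locus of their fibres. Exactly $(q-1)a_p$ points of $T_q(\Fbar)$ lie on $A_p$.

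Let $P$ be a closed point of the generic fibre of $T_q$, with residue field $K$ and closure $\overline P\subset S$. It defines a section of the surface $S_K$ of Lemma \ref{lem:basechange}. Let $\bar\cO(P)$ be the associated line bundle, metrized by $G_\mu$. By \eqref{eq:pairing}, the normalization of $G_\mu$, adjunction and Lemma \ref{lem:basechange},
\[-\bar\cO(P)^2\leq\hdeg(\bar\omega_\mu|\overline P).\]
Since $c_1(\bar L)=k\mu$ and $x(P)$ is a root of unity, \eqref{eq:pairing} also gives $\bar\cO(P)\cdot\bar L=0$. So by \eqref{eq:L}, the class $\bar D=k\bar\cO(P)-\bar L$ on $S_K$ satisfies
\begin{equation}\label{eq:point}
-\bar D^2\leq k^2\,\hdeg(\bar\omega_\mu|\overline P)+k\,[K:\QQ].
\end{equation}

Let $v$ be a place of $K$ over $p\in\cB$. It is unramified, so the geometric fibre of $S_K$ at $v$ is that of $S$ at $p$. The place $v$ accounts for $\log Nv/\log p$ points of $T_q(\Fbar)$. If one of them lies on $A_p$, then the section passes through a geometric component at $v$ that is a copy of $A_p$. On this component $D$ has degree $k-a_p\geq k/2$.

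We apply Lemma \ref{lem:hodge} to these components, use \eqref{eq:point}, and sum over $P$. The degrees $[K:\QQ]$ add up to $k(q-1)$, so
\[\frac{k^2}4\sum_{p\in\cB}\frac{(q-1)a_p}{\delta(A_p)}\log p\leq k^2\,\hdeg(\bar\omega_\mu|T_q)+k^2(q-1).\]
Divide by $k^2(q-1)$, let $q\to\infty$, and apply Proposition \ref{prop:W}.
\end{proof}

\section{Plane curves and bad primes}\label{sec:plane}
In this section, we prove Theorem \ref{thm:intro1}. We first pass to a double cover of the curve $f=0$, so that the components we care about survive in the minimal model, and we set aside some primes that can be bounded directly. We then attach four numbers to each remaining bad prime and prove four inequalities for them. Finally, we show that every such prime makes a definite contribution to one of these inequalities.

Write $h=\log(dH)$. As before, $m$ and $n$ are the degrees of $f$ in $x$ and $y$.

\subsection{A double cover}
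The square roots of $x^6-1,\dots,x^6-d$ generate an extension of $\overline\QQ(x)$ of degree $2^d>n$. So we can fix $t\in\{1,\dots,d\}$ such that $x^6-t$ is not a square in the geometric function field of $f=0$. From now on, $C$ is the smooth projective model of the curve
\[f(x,y)=0,\qquad z^2=x^6-t.\]
It is geometrically connected, and it maps onto the genus two curve $E:z^2=x^6-t$. Hence its genus $g$ is at least $2$. The functions $x$ and $y$ have degrees
\[k=2n\leq2d,\qquad l=2m\leq2d\]
on $C$. Multiplying the elements \eqref{eq:order} by $1$ and by $z$, we see that the discriminant $\Delta$ of $(C,x)$ divides $\Delta_f^2\,(4(x^6-t))^n$. By \eqref{eq:disc}, the size of this cover satisfies
\[\lambda\ll h.\]

We need a genus bound for curves in $E\times\PP^1$. Over any algebraically closed field in which $6t\neq0$, let $\Gamma\subset E\times\PP^1$ be an integral curve on which $x$ and $y$ have degrees $a$ and $b$. The N\'eron--Severi group of $E\times\PP^1$ is generated by the two fibre classes, and $\Gamma$ has degree $a/2$ over $E$. So adjunction gives
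\begin{equation}\label{eq:genus}
2p_a(\Gamma)-2=ab+a-2b\leq a(b+1).
\end{equation}
Applied to the image of $C$, this shows that $g\leq kl$.

\begin{mydef} Let $F_0,\dots,F_n$ be the binary forms of degree $m$ obtained by homogenizing $f_0,\dots,f_n$. A prime $p$ is \emph{exceptional} if it divides $6t$, if it divides $\Delta_f$ in $\ZZ[x]$, or if the $F_j$ have a common zero in $\PP^1(\Fbar)$.
\end{mydef}

\begin{lem}\label{lem:exceptional} The sum of $\log p$ over the exceptional primes is $\ll dh$.
\end{lem}
\begin{proof}
Primes of the first two kinds contribute at most $\log(6d)+\Mah(\Delta_f)$. Since $f$ is absolutely irreducible, the $F_j$ have no common zero over $\overline\QQ$. So two general linear combinations of them are coprime, and the products of the $F_j$ with the monomials of degree $m-1$ span the forms of degree $2m-1$ over $\QQ$. Choose $2m$ of these products that form a basis. Their determinant is a non-zero integer of absolute value at most $(2mH)^{2m}$, and every prime of the third kind divides it.
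\end{proof}

Let $\cX$ be the closure of the curve $f=0$ in $\PP^1_\ZZ\times\PP^1_\ZZ$, and let $Y$ be its normalization in $\QQ(C)$. We take $S$ to be the minimal desingularization of $Y$. Both $x$ and $y$ are morphisms on $S$.

\begin{lem}\label{lem:fibre} Let $p$ be a bad prime that is not exceptional. Then $p$ does not divide $\Delta$, and $S\to S_0$ is an isomorphism over $p$. Moreover, there is a geometric component $A$ at $p$ such that the degrees $a$ and $b$ of $x$ and $y$ on $A$ satisfy
\[1\leq a\leq k/2,\qquad\deg\omega_S|_A\leq a(b+1)+\delta(A).\]
\end{lem}
\begin{proof}
The first claim holds because $\Delta$ divides $\Delta_f^2(4(x^6-t))^n$. For the rest, we work over $\ZZ_{(p)}$. There $E$ has a smooth model $\cE$, which is the normalization of $\PP^1$ in $\QQ(E)$. Since the $F_j$ have no common zero, $x:\cX\to\PP^1$ is finite. Hence $Y$ is finite over $\cE$. By minimality, an exceptional curve of the first kind in $S$ is not contracted in $Y$. It would therefore map onto the special fibre of $\cE$, which has genus two. This is impossible, so $S$ is minimal over $p$.

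Consider $\cX'=\cX\times_{\PP^1}\cE\subset\cE\times\PP^1$. Since $p$ does not divide $2\Delta_f$, the special fibres of $\cX$ and $\cX'$ are generically \'etale over $\PP^1$. So the birational morphism $S\to\cX'$ is an isomorphism over the generic points of the special fibre. The curve $\cX\otimes\Fbar$ is reduced of bidegree $(m,n)$. If it were irreducible, then $f$ would be irreducible over $\Fbar$. So it has at least two components, and the same is true of $\cX'\otimes\Fbar$.

The degrees of $x$ on the components of $\cX'\otimes\Fbar$ are positive and add up to $k$. Choose a component $\Gamma$ on which this degree is at most $k/2$, and let $A$ be the geometric component of $S$ that maps birationally onto it. Then $p_a(A)\leq p_a(\Gamma)$, and $\deg\omega_S|_A=2p_a(A)-2+\delta(A)$ by adjunction. We conclude by \eqref{eq:genus}.
\end{proof}

\subsection{Four inequalities}
Let $\cB$ be any finite set of bad primes that are not exceptional. For each $p\in\cB$, choose $A=A_p$ as in Lemma \ref{lem:fibre}, and set
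\[\delta_p=\delta(A),\qquad\theta_p=\frac ak,\qquad\theta_p'=\frac bl,\qquad\theta_p''=\frac{\deg\omega_S|_A}{2g-2}.\]
The last three numbers measure the share of the fibre taken up by $A$ in three different ways.

\begin{prop}\label{prop:four} With all sums taken over $p\in\cB$, we have
\begin{align}
\sum\delta_p\log p&\ll gh,\label{eq:i1}\\
\sum\frac{\theta_p}{\delta_p}\log p&\ll h,\label{eq:i2}\\
\sum\frac{(\theta_p-\theta_p')^2}{\delta_p}\log p&\ll\frac hg,\label{eq:i3}\\
\sum\frac{(\theta_p-\theta_p'')^2}{\delta_p}\log p&\ll\frac hg.\label{eq:i4}
\end{align}
\end{prop}
\begin{proof}
Recall that $\lambda\ll h$, and that $S=S_0$ over the primes in $\cB$. Inequality \eqref{eq:i1} follows from Lemma \ref{lem:euler} and Theorem \ref{thm:invariants}, and \eqref{eq:i2} is Proposition \ref{prop:components}. For \eqref{eq:i4}, apply Lemma \ref{lem:hodge} to the class $\bar D$ in \eqref{eq:D}, and use $\bar\omega_0^2\geq0$.

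It remains to prove \eqref{eq:i3}. Define $\bar L'$ in the same way as $\bar L$, with $y$ in place of $x$. Its curvature is non-negative, so Lemma \ref{lem:limit} and \eqref{eq:phi} give
\[\bar L'\cdot\bar L\leq\lim_q\frac{\hdeg(\bar L'|T_q)}{q-1}.\]
Since $\varphi\leq\log^+|\cdot|$, the number $\hdeg(\bar L'|T_q)$ is at most the sum of the absolute logarithmic Weil heights of $y(P)$ over $P\in T_q(\CC)$. For large $q$, these values $y(P)$ are the roots, with multiplicity, of the integer polynomial $\prod_{\Phi_q(\zeta)=0}f(\zeta,y)^2$. The sum of their heights is at most the value of $\Mah$ on this polynomial, which is at most $2(q-1)\log((d+1)^2H)$. Hence $\bar L\cdot\bar L'\ll h$. Using \eqref{eq:L} for both bundles, and $g\leq kl$, we obtain
\[-\Big(\frac{\bar L}k-\frac{\bar L'}l\Big)^2\leq\frac{2\,\bar L\cdot\bar L'}{kl}+\frac1{gk}+\frac1{gl}\ll\frac hg.\]
Now apply Lemma \ref{lem:hodge}.
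\end{proof}

The genus of a component is at most quadratic in its share of the fibre. So a small, loosely attached component cannot carry its proportional part of the dualizing sheaf. The next lemma makes this precise.

\begin{lem}\label{lem:cases} Each $p\in\cB$ satisfies at least one of the following conditions:
\[\delta_p\geq\frac g{24d},\qquad\theta_p\geq\frac g{24d^2},\qquad|\theta_p-\theta_p'|\geq\frac1{4d},\qquad|\theta_p-\theta_p''|\geq\frac1{4d}.\]
\end{lem}
\begin{proof}
Suppose that all four fail, and drop the index $p$. Since $a\geq1$ and $k\leq2d$, we have $1\leq2d\theta$. The failure of the last two conditions then gives $\theta'\leq3\theta/2$ and $\theta''\geq\theta/2$. In particular,
\[a\leq2d\theta,\qquad b+1\leq3d\theta+2d\theta=5d\theta.\]
By Lemma \ref{lem:fibre} and the failure of the first two conditions,
\[\deg\omega_S|_A\leq10d^2\theta^2+\delta<\frac{10g\theta}{24}+\frac{2g\theta}{24}=\frac{g\theta}2.\]
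But $\deg\omega_S|_A=(2g-2)\theta''\geq(g-1)\theta\geq g\theta/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro1}]
We claim that every $p\in\cB$ satisfies
\[1\leq\frac{24d}g\,\delta_p+d\,\frac{\theta_p}{\delta_p}+dg\,\frac{(\theta_p-\theta_p')^2}{\delta_p}+dg\,\frac{(\theta_p-\theta_p'')^2}{\delta_p}.\]
If $\delta_p\geq g/(24d)$, the first term is at least $1$. Otherwise $1/\delta_p>24d/g$, and by Lemma \ref{lem:cases} one of the other three terms is at least $1$. Multiply by $\log p$ and sum over $\cB$. By Proposition \ref{prop:four}, each of the four resulting sums is $\ll dh$; the genus cancels in every case. This holds for every finite set $\cB$ of bad primes that are not exceptional. Together with Lemma \ref{lem:exceptional}, it proves the theorem.
\end{proof}

\section{Examples of large bad primes}\label{sec:example}
In this section, we check that the bounds cannot be improved by more than a constant factor when $H\geq d$. Polynomials that are linear in $y$ were used for lower bounds by Ruppert \cite{ruppert99}. The following simple version is unconditional.

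\begin{eg}\label{eg:sharp} Let $d,H\geq2$. By Bertrand's postulate, there is a prime $p$ with $H^d<p<2H^d$. Expanding $p$ in base $H$ gives a polynomial $w(x)$ of degree $d$, with coefficients in $\{0,\dots,H-1\}$, such that $w(H)=p$. Set
\[f=(x-H)y+w(x).\]
This has degree $d$ and height $H$. It is absolutely irreducible, because it is linear in $y$ with coprime coefficients. Modulo $p$ it has the proper factor $x-H$. So $p$ is bad, and if $H\geq d$, then
\[\log p>d\log H\geq\tfrac12d\log(dH).\]
\end{eg}

\begin{eg} Let $g\geq2$, let $p>2g+2$ be a prime, and set
\[f=y^2-x^{2g+2}+p.\]
Then $d=2g+2$, $H=p$, and the curve has genus $g$. Its usual hyperelliptic model is regular over $p$. The fibre at $p$ consists of the two smooth rational curves $y=\pm x^{g+1}$, which meet at one point with multiplicity $g+1$. Each has $\delta=g+1$, so the model is minimal at $p$, and $e_p=3-(2-2g)=2g+1$. Hence
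\[e_p\log p\geq g\log(dH),\]
and the last bound in Theorem \ref{thm:intro2} is attained up to a constant.
\end{eg}

\end{document}
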